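\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\rbar}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sgn}{sgn}

\title[The number of rational newforms]{Mod-2 Galois representations and the number of rational newforms}
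\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each even weight $k$, we bound the number of newforms on $\Gamma_0(N)$ with rational coefficients. For prime $N$, this number is bounded outside a set of primes of arbitrarily small density. It is at most $\exp(O((\log\log N)^2))$ for almost all integers $N$, and its sum over $N \leq X$ is $O(X^{2-\delta})$, with $\delta = 1/5$ in weight $4$. For $k \geq 4$, earlier bounds saved only a factor $N^{o(1)}$ over the dimension of the space. We also show that for almost all $N$, almost no newforms have coefficients in $\ZZ_2$. The proofs combine the $2$-adic deformation theory of mod-2 Galois representations with counts of cubic and quartic fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counts and theorems}

Fix a positive even integer $k$. Let $R_k(N)$ be the number of normalized newforms in $S_k(\Gamma_0(N))$ whose Fourier coefficients are rational. The total number of newforms of level $N$ is $N^{1+o(1)}$, and for $k \geq 4$ the known upper bounds for $R_k(N)$ at general levels also have the form $N^{1+o(1)}$.

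We prove the following statements unconditionally, in every weight.
\begin{itemize}
\item For each $\eps > 0$ there is a constant $C$ such that $R_k(N) \leq C$ for all primes $N$ outside a set of upper density $\eps$.
\item For almost all integers $N$, we have $R_k(N) \leq \exp(O((\log\log N)^2))$.
\item There are $O(X^{2-\delta})$ rational newforms of level at most $X$, where $\delta > 0$ depends on $k$. In weight $4$ there are $O(X^{9/5})$.
\item Along a set of levels of density one, the proportion of newforms with coefficients in $\ZZ_2$ tends to zero.
\end{itemize}
The precise statements are Theorems~\ref{main} and~\ref{twoadic}. The first three extend to newforms whose Hecke field has bounded degree and has a prime of norm $2$. Assuming the discriminant multiplicity conjecture for number fields, we obtain the bound $O(N^\eps)$ for every level and for all Hecke fields of bounded degree (Theorem~\ref{conditional}).

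The main idea is as follows. The newforms that lift a given mod-2 representation are points of a $2$-adic polydisc, on which every Fourier coefficient is a power series. The dimension of the polydisc is controlled by the $2$-rank of the class group of a cubic field. If there are many points and the dimension is small, then a determinant of Fourier coefficients is divisible by a power of $2$ too large for Deligne's bound (Theorem~\ref{det}). This is the determinant method of Bombieri--Pila \cite{bombieri-pila}, in the $p$-adic form of Heath-Brown \cite{heath-brown}, with a deformation space in place of an algebraic variety. The archimedean half of the argument is the usual estimate for the discriminant of a Hecke algebra; see for instance \cite[\S 3]{kmrx2}.

In prime level we use the Faltings--Serre method \cite{faltings, livne} instead. We combine it with a sieve on cubic and quartic fields to show that, for most $N$, a bounded number of Hecke eigenvalues separate the lifts.

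\subsection{Motivation: rational newforms in higher weight}

Kedlaya and Medvedovsky \cite{km} studied the maximal ideals with residue field $\FF_2$ in Hecke algebras of weight $2$ and prime level. Their aim was to rule out rational newforms cheaply during tabulation. They point out that this matters even more for $k > 2$, where one has no general way to construct the associated Galois representations. Rational newforms are expected to be very rare in these weights \cite{roberts}, but little in this direction has been proved.

In weight $2$, rational newforms come from elliptic curves and can be counted through diophantine equations. Brumer and Silverman \cite{brumer-silverman} proved that $R_2(N) \ll N^{1/2+\eps}$, and the exponent has since been lowered, beginning with Helfgott and Venkatesh \cite{helfgott-venkatesh}. Duke and Kowalski \cite{duke-kowalski} used the Davenport--Heilbronn theorem to prove that $\sum_{N \leq X} R_2(N) \ll X^{1+\eps}$. Jeong, Oh, and Park \cite{jop} have derived an asymptotic formula of order $X^{5/6}$ for the number of elliptic curves of conductor at most $X$ from Vojta's conjecture, of which a proof has been announced. We claim no improvement on these bounds for elliptic curves.

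For $k \geq 4$ there is no such equation. The available tool has been the equidistribution of Hecke eigenvalues. Serre \cite{serre} used it to show that, among levels prime to a fixed prime, the proportion of newforms with Hecke field of bounded degree tends to zero. Quantitative versions are due to Murty--Sinha \cite{murty-sinha}, Sarnak--Zubrilina \cite{sarnak-zubrilina}, and Kumar--Mondal--Ross--Xue \cite{kmrx1}. Each of them saves a factor $N^{o(1)}$. To our knowledge, no power saving was known in any weight $k \geq 4$, even on average over $N$. The closest precedent for our use of quartic fields is the count of octahedral forms of weight one by Bhargava and Ghate \cite{bhargava-ghate}.

\subsection{Additional questions}

We do not prove that most levels carry no rational newform at all. We also do not obtain a power saving at every individual level, because a cubic field might have a very large $2$-rank. Finally, our unconditional results require a prime of norm $2$ in the Hecke field. For larger residue fields, the general bounds on the number of residual representations still come from the dimension of the space of forms \cite{alberts}. Section~\ref{sec:general} shows that the second and third limitations reduce to a standard conjecture on counting number fields.

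\section{Rational newforms and their reductions mod 2}

A \emph{newform} always means a normalized newform of weight $k$ on $\Gamma_0(N)$. We fix embeddings of $\QQbar$ into $\CC$ and into $\QQbar_\ell$ for each prime $\ell$. Let $\OO$ be the ring of integers of a finite extension of $\QQ_\ell$ inside $\QQbar_\ell$. Write $\pi$ for a uniformizer, $e$ for the ramification index, and $\FF$ for the residue field. A newform $f$ is \emph{$\OO$-valued} if $a_n(f) \in \OO$ for all $n$.

Implied constants may depend on $k$, on $\OO$, and on parameters called $D$ and $\eps$. Number fields are counted up to isomorphism. Densities of sets of primes are relative to the set of all primes. We write $\omega(N)$ for the number of primes dividing $N$, and we put $s = \omega(2N)$.

Let $G$ be the Galois group of the maximal extension of $\QQ$ unramified outside $\ell N \infty$. By Deligne \cite{deligne}, each $\OO$-valued newform $f$ has a continuous representation $\rho_f \colon G \to \GL_2(\OO)$ with
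\[
\tr \rho_f(\frob_p) = a_p(f), \qquad \det \rho_f(\frob_p) = p^{k-1} \qquad (p \nmid \ell N).
\]
We fix one such $\rho_f$ and write $\rbar_f$ for its reduction mod $\pi$, without semisimplifying. By Carayol \cite{carayol}, the conductor exponent of $\rho_f$ at $p \neq \ell$ is $v_p(N)$, and inertia at $p$ acts unipotently when $v_p(N) = 1$. Reduction mod $\pi$ does not increase the conductor exponent \cite{carayol2}.

Suppose now that $\FF = \FF_2$, so that $\GL_2(\FF) \cong S_3$. A homomorphism $\rbar \colon G \to \GL_2(\FF_2)$ is of one of two kinds.
\begin{enumerate}
\item It is reducible. Its image then has order at most $2$, and its trace is zero.
\item It is irreducible. The stabilizer of a nonzero vector then fixes a cubic field, which we call \emph{the cubic field of $\rbar$}.
\end{enumerate}

\begin{prop}\label{cubicdisc}
If $\FF = \FF_2$ and $\rbar_f$ is irreducible with cubic field $K$, then $\disc K$ divides $8N$.
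\end{prop}

\begin{proof}
Every cubic field has $v_2(\disc K) \leq 3$. For odd $p$, the exponent $v_p(\disc K)$ is the conductor exponent of the composite of $\rbar_f$ with the irreducible two-dimensional complex representation of $S_3$. This composite reduces to $\rbar_f$ mod $2$. The two have the same Swan conductor, because wild inertia has odd order. They also have inertia invariants of the same codimension, namely $0$, $1$, or $2$ according as the image of inertia has order $1$, $2$, or a multiple of $3$. Hence $v_p(\disc K) \leq v_p(N)$.
\end{proof}

Let $\cK(N)$ be the set of cubic fields whose discriminant divides $8N$. Put
\[
h_2(K) := \#\cl(K)[2], \qquad H(N) := 1 + \sum_{K \in \cK(N)} h_2(K).
\]
For $D \geq 1$, let $R_{k,D}(N)$ be the number of newforms of level $N$ whose Hecke field has degree at most $D$ and has a prime ideal of norm $2$. Thus $R_{k,1}(N) = R_k(N)$. Our main result is proved in section~\ref{sec:proofs}.

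\begin{theorem}\label{main}
Let $k \geq 2$ be even and let $D \geq 1$.
\begin{enumerate}
\item\label{prime} {\bf Prime levels:} For each $\eps > 0$ there is a constant $C$ such that the primes $N$ with $R_{k,D}(N) > C$ have upper density at most $\eps$.
\item\label{every} {\bf All levels:} For each $\eps > 0$ there is a constant $C \geq 1$ such that
\[
R_{k,D}(N) \ll N^\eps H(N)^C .
\]
\item\label{most} {\bf Almost all levels:} There is a constant $C$ such that, for $X \geq 3$, all but $O(X/(\log X)^2)$ integers $N \leq X$ satisfy
\[
R_{k,D}(N) \leq \exp\big(C(\log\log X)^2\big).
\]
\item\label{total} {\bf The total count:} There is a constant $\delta > 0$ such that
\[
\sum_{N \leq X} R_{k,D}(N) \ll X^{2-\delta}.
\]
For $D = 1$ and $k \geq 4$, one may take $\delta = 4/(5\log_2(4k))$.
\end{enumerate}
\end{theorem}

Part \eqref{prime} implies that if $\psi(N)$ tends to infinity, however slowly, then $R_k(N) \leq \psi(N)$ for almost all primes $N$.

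\section{Deformation theory and field-counting preliminaries}

\subsection{Lifts of a residual representation}

In this subsection $\ell$ and $\OO$ are arbitrary. For a continuous homomorphism $\rbar \colon G \to \GL_2(\FF)$, let $\ad\rbar$ be $M_2(\FF)$ with $G$ acting by conjugation. Let $d(\rbar)$ be the dimension of the space of continuous cocycles $Z^1(G, \ad\rbar)$, which is finite by Hermite's theorem.

We use the framed form of Mazur's deformation theory; see \cite{mazur} and \cite[\S 3]{gee}. It needs no irreducibility hypothesis. There is a universal lift of $\rbar$ to a complete local $\OO$-algebra, and this algebra is a quotient of $\OO[[x_1, \dots, x_{d(\rbar)}]]$. Every lift of $\rbar$ to $\GL_2(\OO)$ arises from the universal one by specializing the $x_i$ to elements of $\pi\OO$.

Define the \emph{type} of an $\OO$-valued newform $f$ to consist of $\rbar_f$ and the integers $a_p(f)$ for $p \mid N$. By \cite{atkin-lehner}, $a_p(f) = \pm p^{k/2-1}$ if $v_p(N) = 1$, and $a_p(f) = 0$ if $p^2 \mid N$. So each $\rbar$ belongs to at most $2^{\omega(N)}$ types.

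\begin{lemma}\label{series}
Fix a type with residual representation $\rbar$, and put $d = d(\rbar)$. There are power series $\Phi_n \in \OO[[x_1, \dots, x_d]]$, indexed by the positive integers $n$ prime to $\ell$, with the following property. For every $\OO$-valued newform $f$ of this type, there is a point $x_f \in (\pi\OO)^d$ such that $a_n(f) = \Phi_n(x_f)$ for all such $n$.
\end{lemma}

\begin{proof}
Let $x_f$ be the point corresponding to $\rho_f$. For $p \nmid \ell N$, let $\Phi_p$ be a power series that maps to the trace of $\frob_p$ in the universal lift. For $p \mid N$ with $p \neq \ell$, let $\Phi_p$ be the constant prescribed by the type. The Hecke relations express $a_n$ as an integer polynomial in the $a_p$ with $p \mid n$, and this polynomial depends only on $n$, $k$, and $N$. Define $\Phi_n$ by the same polynomial.
\end{proof}

\subsection{Mod-2 tangent spaces}

For the rest of this section, $\ell = 2$ and $\FF = \FF_2$.

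Let $\xi \in \GL_2(\FF_2)$ have order $3$. The three elements of order $2$ have sum zero, so together with $0$ they form a two-dimensional subspace $V$ of $M_2(\FF_2)$. As modules for $S_3$ acting by conjugation,
\begin{equation}\label{decomp}
M_2(\FF_2) = (\FF_2\,\xi \oplus \FF_2\,\xi^2) \oplus V, \qquad
\{A \in M_2(\FF_2) : \tr A = 0\} = \FF_2 \cdot 1 \oplus V.
\end{equation}
Here $\FF_2\,\xi \oplus \FF_2\,\xi^2$ is the permutation module on two letters. The module $V$ is irreducible, and $\FF_2 \oplus V$ is the permutation module on three letters.

\begin{lemma}\label{tangent}
Let $\Sigma$ be the set of continuous homomorphisms $\rbar \colon G \to \GL_2(\FF_2)$ that are reducible or have cubic field in $\cK(N)$. For every real $u \geq 2$,
\[
\sum_{\rbar \in \Sigma} u^{d(\rbar)} \leq u^{19s} H(N)^{\log_2 u}.
\]
\end{lemma}

\begin{proof}
Let $F$ be a field of degree $n$ corresponding to an open subgroup $G_F$ of $G$. By Shapiro's lemma,
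\[
H^1(G, \FF_2[G/G_F]) = \Hom(G_F, \FF_2).
\]
Let $S$ be the set of places of $F$ dividing $2N\infty$, so that $\#S \leq n(s+1)$. By Kummer theory, $\Hom(G_F, \FF_2)$ is an extension of the $2$-torsion of the $S$-class group by the $S$-units modulo squares. Its dimension is therefore at most $n(s+1) + \log_2 h_2(F)$. If $n \leq 2$, genus theory gives $\log_2 h_2(F) \leq s$.

Put $r = \log_2 h_2(K)$ if $\rbar$ has cubic field $K$, and $r = 0$ if $\rbar$ is reducible. By \eqref{decomp}, $\ad\rbar$ is a direct summand of the sum of a permutation module on two letters and one on three letters. Applying the previous paragraph to each orbit gives
\[
\dim H^1(G, \ad\rbar) \leq (3s+2) + (4s+3+r).
\]
The coboundaries have dimension at most $3$. Hence $d(\rbar) \leq r + 7s + 8 \leq r + 15s$.

There are at most $3 \cdot 2^{s+1}$ reducible $\rbar$, and each cubic field comes from at most six $\rbar$. So the sum is at most
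\[
6 \cdot 2^s u^{15s} \Big(1 + \sum_{K \in \cK(N)} h_2(K)^{\log_2 u}\Big).
\]
The lemma follows, since $6 \cdot 2^s \leq u^{4s}$ and $\log_2 u \geq 1$.
\end{proof}

\subsection{Separating lifts in prime level}

By an \emph{$S_n$-field} we mean a field of degree $n$ whose Galois closure has group $S_n$. We say that it \emph{belongs to} an odd prime $N$ if its discriminant is $\pm 2^a N$ for some $a$. For $n \leq 4$, necessarily $a \leq 11$.

If $N$ is an odd prime, then every $K \in \cK(N)$ is an $S_3$-field belonging to $N$. Indeed, every cubic field has $|\disc K| \geq 23$, so $N$ divides $\disc K$ exactly once.

Let $y \geq 5$. Call a prime $N > y$ \emph{$y$-good} if the following conditions hold.
\begin{enumerate}
\item[(a)] Every element of $\Gal(\QQ(\sqrt{-1}, \sqrt{2}, \sqrt{N})/\QQ)$ is the Frobenius element of an odd prime $p \leq y$.
\item[(b)] Every $S_3$-field belonging to $N$ has an inert prime $p \leq y$ with $p \equiv 3 \bmod 8$, and an inert prime $p \leq y$ with $p \equiv 5 \bmod 8$.
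\item[(c)] Every $S_4$-field belonging to $N$ has an odd inert prime $p \leq y$.
\end{enumerate}

\begin{prop}\label{separate}
Let $N$ be $y$-good, and let $f \neq g$ be $\OO$-valued newforms of level $N$. Suppose that $\rbar_f$ and $\rbar_g$ are both reducible, or are both irreducible with the same cubic field. Then $a_p(f) \neq a_p(g)$ for some odd prime $p \leq y$.
\end{prop}

\begin{proof}
Put $T_f = \tr\rho_f$ and $T_g = \tr\rho_g$. These functions differ, by strong multiplicity one. The two representations have the same determinant $\chi$, and $\chi \equiv 1 \bmod \pi$.

\emph{The reducible case.} This argument is a form of Livn\'e's criterion \cite{livne}; see also \cite{chenevier}. Write $T_f - T_g = \pi^n t$, where $t \colon G \to \OO$ has nonzero reduction $\bar t$. The identity
\[
\tr(AB) + \det(B)\tr(AB^{-1}) = \tr(A)\tr(B)
\]
for $2 \times 2$ matrices gives, for $x, z \in G$,
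\[
t(xz) + \chi(z)\, t(xz^{-1}) = T_f(x)\, t(z) + t(x)\, T_g(z).
\]
Both $T_f$ and $T_g$ vanish mod $\pi$, so $\bar t(xz) = \bar t(xz^{-1})$. Replacing $x$ by $xz$ gives $\bar t(xz^2) = \bar t(x)$. Thus $\bar t$ factors through the largest quotient of $G$ of exponent $2$, which is the group in (a). Hence $\bar t(\frob_p) \neq 0$ for some odd $p \leq y$.

\emph{The irreducible case.} The common cubic field $K$ is an $S_3$-field, and every automorphism of $S_3$ is inner. So we may conjugate $\rho_g$ by an element of $\GL_2(\OO)$ to arrange that $\rbar_g = \rbar_f =: \rbar$. Choose the conjugate so that $\rho_g \equiv \rho_f \bmod \pi^n$ with $n \geq 1$ as large as possible. A maximum exists because $T_f \neq T_g$. Then
\[
\rho_g \equiv (1 + \pi^n c)\rho_f \bmod \pi^{n+1}
\]
for a cocycle $c \in Z^1(G, \ad\rbar)$. By the maximality of $n$, this cocycle is not a coboundary. The reduction of $(T_g - T_f)/\pi^n$ is
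\[
\bar t(x) = \tr\big(c(x)\rbar(x)\big).
\]
Since the determinants agree, $\tr c = 0$. By \eqref{decomp}, we have $c = a \cdot 1 + b$ with $a \in \Hom(G, \FF_2)$ and $b \in Z^1(G, V)$.

Suppose first that $b$ is not a coboundary. Consider the homomorphism
\[
(b, \rbar) \colon G \to V \rtimes S_3 \cong S_4 .
\]
Its image maps onto $S_3$ and meets $V$ in $0$ or in $V$. All complements of $V$ in $S_4$ are conjugate, so the first possibility would make $b$ a coboundary. The homomorphism is therefore surjective, and it defines an $S_4$-field $F$.

Let $x \in G$ be such that $\sigma = \rbar(x)$ has order $2$. Then $\bar t(x) = \tr(b(x)\sigma)$. This equals $1$ exactly when $b(x) \notin \{0, \sigma\}$, which happens exactly when $(b(x), \sigma)$ has order $4$. In particular, $\bar t(x) = 1$ whenever $x$ maps to a $4$-cycle.

The image in $S_4$ of inertia at $N$ is cyclic, as $N > 5$. Its image in $S_3$ has order $2$, as $v_N(\disc K) = 1$. So it is generated by a transposition or by a $4$-cycle. On inertia at $N$, both $\rho_f$ and $\rho_g$ are unipotent, so $\bar t$ vanishes there. This excludes a $4$-cycle, and hence $F$ belongs to $N$. By (c), some odd prime $p \leq y$ is inert in $F$. For this prime, $\bar t(\frob_p) = 1$.

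Suppose next that $b$ is a coboundary. It then contributes nothing to $\bar t$, so $\bar t = a \cdot \tr\rbar$. Let $\sgn \colon G \to \FF_2$ be the sign character of $\rbar$. The cocycle $\sgn \cdot\, 1$ is the coboundary of $\xi$, so $a \notin \{0, \sgn\}$. Since $\sgn$ is ramified at $N$, one of $a$ and $a + \sgn$ is a nonzero character $a'$ of $\Gal(\QQ(\sqrt{-1}, \sqrt{2})/\QQ) = (\ZZ/8\ZZ)^\times$. This character is nonzero on $3$ or on $5$. By (b), there is an odd prime $p \leq y$, inert in $K$, with $a'(\frob_p) = 1$. For this prime $\sgn(\frob_p) = 0$ and $\tr\rbar(\frob_p) = 1$. Hence $\bar t(\frob_p) = 1$.
\end{proof}

\subsection{Counting cubic and quartic fields}

We need three known results.
\begin{enumerate}
\item[(F1)] The sum of $h_2(K)$ over the $S_3$-fields with $|\disc K| \leq Y$ is $O(Y)$ (Bhargava \cite[Theorem~5]{bhargava}).
\item[(F2)] If $K$ is an $S_3$-field, there are at least $h_2(K) - 1$ distinct $S_4$-fields with cubic resolvent $K$ and discriminant $\disc K$ (Heilbronn \cite{heilbronn}; see \cite[\S 3]{bhargava}).
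\item[(F3)] Let $n \in \{3, 4\}$ and let $q$ be squarefree. For each $p \mid q$, prescribe either an unramified splitting type or that $p$ ramifies. The number of $S_n$-fields with $|\disc| \leq Y$ that satisfy these conditions is
\[
c_n Y \prod_{p \mid q} \mu_p + O(q^A Y^{1-\eta}),
\]
where $c_n$, $A$, $\eta$ are absolute positive constants. For ramification, $\mu_p = r_n(p) = 1/p + O(1/p^2)$, and $r_n(p) < 1$. For an unramified type, $\mu_p$ is $1 - r_n(p)$ times the proportion of elements of $S_n$ with the corresponding cycle type. (See Taniguchi--Thorne \cite{taniguchi-thorne} for $n = 3$, and Ellenberg--Pierce--Wood \cite[Theorem~5.1]{epw} for $n = 4$.)
\end{enumerate}

\begin{lemma}\label{sieve}
Let $n \in \{3, 4\}$ and let $P$ be a finite set of odd primes. Consider the $S_n$-fields that belong to a prime $N \leq X$ and in which no prime of $P$ is inert. For $X$ large in terms of $P$, their number is
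\[
\ll (1 - 1/n)^{\#P} \frac{X}{\log X},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $Y = 2^{11}X$ and $z = X^{\eta/(4A+4)}$, and assume that $z$ exceeds every prime of $P$. The fields belonging to primes $N < z$ number $O(z)$, which is negligible. Each remaining field has $|\disc| \leq Y$, is unramified at every odd prime below $z$, and is not inert at any prime of $P$.

Start with the $S_n$-fields with $|\disc| \leq Y$ that are unramified and not inert at every prime of $P$. Sift out those ramified at an odd prime $p < z$ with $p \notin P$. By (F3), this is a sieve problem of dimension one, uniformly in $P$. The upper bound sieve of level $z^2$ \cite[Chapter~6]{iwaniec-kowalski} bounds the number of survivors by
\[
O\Big(Y (1 - 1/n)^{\#P} \prod_{2 < p < z} (1 - r_n(p))\Big) + O_P\big(z^{2A+2} Y^{1-\eta}\big).
\]
The product is $O(1/\log X)$, and the second term is $O_P(X^{1-\eta/2})$.
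\end{proof}

\begin{prop}\label{averages}
Let $X \geq 3$.
\begin{enumerate}
\item\label{avall} We have $\sum_{N \leq X} H(N) \ll X(\log X)^3$.
\item\label{avprime} The sum of $H(N)$ over primes $N \leq X$ is $O(X/\log X)$.
\item\label{avgood} The upper density of the primes that are not $y$-good tends to $0$ as $y \to \infty$.
\end{enumerate}
\end{prop}

\begin{proof}
\eqref{avall} There are $O(Y^{1/2})$ cyclic cubic fields of discriminant at most $Y$ \cite{cohn}. By Landau's bound, each has class number $O(Y^{1/2}(\log Y)^2)$. Together with (F1), this shows that the sum of $h_2(K)$ over all cubic fields with $|\disc K| \leq Y$ is $O(Y(\log Y)^2)$. A given $K$ lies in $\cK(N)$ for at most $8X/|\disc K|$ integers $N \leq X$. Partial summation gives the claim.

\eqref{avprime} For an odd prime $N$, (F2) shows that $H(N) - 1$ is at most the number of $S_3$-fields and $S_4$-fields belonging to $N$. Apply Lemma~\ref{sieve} with $P$ empty.

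\eqref{avgood} The Frobenius element of $p$ in (a) is determined by $p \bmod 8$ and $\left(\frac{N}{p}\right)$. Fix an odd class mod $8$ and a sign, and let $j$ be the number of primes $p \leq y$ in that class. By Dirichlet's theorem, the primes $N$ for which none of these $j$ symbols has the given sign have density $2^{-j}$. This tends to $0$ as $y \to \infty$, which deals with (a). For (b), apply Lemma~\ref{sieve} with $P$ the set of primes up to $y$ congruent to $3$ mod $8$, and again with those congruent to $5$ mod $8$. For (c), apply it with $P$ the set of odd primes up to $y$.
\end{proof}

\section{Newforms with coefficients in a fixed $\ell$-adic ring}

Parts \eqref{every}--\eqref{total} of Theorem~\ref{main} follow from an inequality that holds for all $\ell$ and $\OO$ and makes no assumption on Hecke fields. Let $\tau$ be the divisor function, and put
\[
B := \frac{k}{12}\,[\SL_2(\ZZ) : \Gamma_0(\ell^2 N)], \qquad
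W := \Big(\sum_{n \leq B} \tau(n)^2 n^{k-1}\Big)^{1/2}, \qquad
L := e \log_\ell W.
\]
We have $1 \leq B \ll N\log 2N$ and $1 \leq W^2 \ll B^k(\log 2B)^3$. Hence
\begin{equation}\label{Lbound}
0 \leq L \leq \frac{ek}{2}\log_\ell N + O(\log\log 3N).
\end{equation}

\begin{theorem}\label{det}
Let $\cF$ be a nonempty set of $\OO$-valued newforms of level $N$. Let $\cF^*$ be the set of all their $\Gal(\QQbar/\QQ)$-conjugates, and put $\kappa = \#\cF^*/\#\cF$. For every real $u > 1$,
\[
\#\cF \leq 2^{\omega(N)} \Big(1 - \frac{1}{u}\Big)^{-\kappa L} \sum_{\rbar} u^{d(\rbar)},
\]
where $\rbar$ runs over the set $\{\rbar_f : f \in \cF\}$.
\end{theorem}

For Hecke fields of degree at most $D$, we have $\kappa \leq D$. The theorem is also useful when $\kappa$ is large. It then limits the number of newforms defined over $\ZZ_2$, whatever their global degree.

\begin{theorem}\label{twoadic}
Suppose that $\OO$ has residue field $\FF_2$. Let $M(N)$ be the number of $\OO$-valued newforms of level $N$.
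\begin{enumerate}
\item\label{twoprime} {\bf Prime levels:} For each $\eps > 0$ there is a constant $\delta > 0$ such that the primes $N$ with $M(N) > N^{1-\delta}$ have upper density at most $\eps$.
\item\label{twomost} {\bf Almost all levels:} There is a constant $c > 0$ such that, for large $X$, all but $O(X/(\log X)^2)$ integers $N \leq X$ satisfy
\[
M(N) \leq X^{1 - c/\log\log X}.
\]
\end{enumerate}
\end{theorem}

For large $N$, the total number of newforms is $\gg N/\log\log N$ \cite{martin}. So part \eqref{twomost} shows that the proportion of $\OO$-valued newforms tends to zero along a set of levels of density one.

\section{Proofs of theorems}\label{sec:proofs}

We prove Theorem~\ref{det} first and specialize it to residue field $\FF_2$. We then deduce Theorems~\ref{main} and~\ref{twoadic}.

\subsection{Proof of Theorem~\ref{det}}

Put $m = \#\cF$ and $m^* = \#\cF^*$. For $f \in \cF^*$, the series $\sum_{\ell \nmid n} a_n(f) q^n$ is a nonzero element of $S_k(\Gamma_0(\ell^2 N))$. These $m^*$ forms are eigenvectors for the $T_p$ with $p \nmid \ell N$, and they have distinct systems of eigenvalues. So they are linearly independent. By the valence formula, a nonzero form in this space vanishes at infinity to order at most $B$. There are therefore integers $n_1, \dots, n_{m^*} \leq B$, all prime to $\ell$, such that
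\[
\Delta := \det\big(a_{n_j}(f)\big)_{f \in \cF^*,\ 1 \leq j \leq m^*} \neq 0 .
\]

The number $\Delta$ is an algebraic integer. Since $\Gal(\QQbar/\QQ)$ permutes the rows, $\Delta^2$ is a nonzero rational integer. Deligne's bound $|a_n(f)| \leq \tau(n) n^{(k-1)/2}$ and Hadamard's inequality give $|\Delta| \leq W^{m^*}$. Let $v$ be the valuation on $\QQbar_\ell$ with $v(\pi) = 1$. Then
\begin{equation}\label{upper}
v(\Delta) \leq e\, m^* \log_\ell W = m\kappa L .
\end{equation}

Let $f \in \cF$ have type $t(f)$. By Lemma~\ref{series}, the row of $f$ is a convergent sum
\[
\sum_{\alpha} x_f^{\alpha}\, w_{t(f), \alpha}, \qquad \alpha \in \ZZ_{\geq 0}^{d(\rbar_f)},
\]
where the vector $w_{t, \alpha} \in \OO^{m^*}$ depends only on the type $t$ and on $\alpha$. Write $|\alpha|$ for the sum of the entries of $\alpha$, so that $v(x_f^\alpha) \geq |\alpha|$.

Expand $\Delta$ by multilinearity in the rows indexed by $\cF$. This gives one term for each family $(\alpha_f)_{f \in \cF}$. The remaining rows are integral, so that term has valuation at least $\sum_f |\alpha_f|$. It vanishes if two of the pairs $(t(f), \alpha_f)$ coincide, because two rows are then proportional. Some nonzero term has valuation at most $v(\Delta)$. By \eqref{upper}, there is thus a family $(\alpha_f)$ for which the pairs $(t(f), \alpha_f)$ are distinct and
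\[
\frac{1}{m}\sum_{f \in \cF} |\alpha_f| \leq \kappa L .
\]

Put $\theta = 1 - 1/u$. By the inequality of arithmetic and geometric means, and then by the distinctness of the pairs,
\[
m\,\theta^{\kappa L} \leq \sum_{f \in \cF} \theta^{|\alpha_f|}
\leq 2^{\omega(N)} \sum_{\rbar}\ \sum_{\alpha \in \ZZ_{\geq 0}^{d(\rbar)}} \theta^{|\alpha|}
= 2^{\omega(N)} \sum_{\rbar} u^{d(\rbar)} .
\]
This proves Theorem~\ref{det}. \qed

\subsection{Specialization to residue field $\FF_2$}\label{sec:special}

Suppose that $\FF = \FF_2$. Combining Theorem~\ref{det}, Proposition~\ref{cubicdisc}, and Lemma~\ref{tangent} gives
\begin{equation}\label{key}
\#\cF \leq (1 - 1/u)^{-\kappa L}\, u^{20s} H(N)^{\log_2 u} \qquad (u \geq 2).
\end{equation}
For $u = 2 + \kappa L$, the first factor is at most $\exp(\kappa L/(u-1)) < 3 < u^2$. Hence
\begin{equation}\label{key2}
\#\cF \leq (2 + \kappa L)^{\lambda(N)}, \qquad \lambda(N) := 22s + \log_2 H(N).
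\end{equation}

We have $\sum_{N \leq X} 2^{\omega(N)} \ll X\log X$. By this and Proposition~\ref{averages}\eqref{avall}, all but $O(X/(\log X)^2)$ integers $N \leq X$ satisfy $2^{\omega(N)} \leq (\log X)^3$ and $H(N) \leq (\log X)^5$. For these $N$,
\begin{equation}\label{typical}
\lambda(N) \ll \log\log X .
\end{equation}

There are finitely many totally ramified extensions of $\QQ_2$ of degree at most $D$ inside $\QQbar_2$. For the ring of integers $\OO$ of each of them, let $\cF_\OO$ be the set of $\OO$-valued newforms of level $N$ with Hecke field of degree at most $D$. Every newform counted by $R_{k,D}(N)$ has a Galois conjugate in some $\cF_\OO$. Therefore
\begin{equation}\label{reduce}
R_{k,D}(N) \leq D \sum_{\OO} \#\cF_\OO .
\end{equation}
Each nonempty $\cF_\OO$ has $\kappa \leq D$.

\subsection{Proof of Theorem~\ref{main}\eqref{prime}}

By parts \eqref{avprime} and \eqref{avgood} of Proposition~\ref{averages}, we can choose $y$ and $T$ so that every prime $N$ outside a set of upper density at most $\eps$ is $y$-good and has $H(N) \leq T$. Fix such an $N$.

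Divide $\cF_\OO$ into the class of forms with $\rbar_f$ reducible and one class for each cubic field in $\cK(N)$. There are at most $H(N) \leq T$ classes. By Proposition~\ref{separate}, a form is determined within its class by the tuple $(a_p(f))_{2 < p \leq y}$. Each $a_p(f)$ is an algebraic integer of degree at most $D$, and all its conjugates have absolute value at most $2p^{(k-1)/2}$. The number of such tuples is finite and depends only on $k$, $D$, and $y$. Now \eqref{reduce} bounds $R_{k,D}(N)$ independently of $N$. \qed

\subsection{Proof of Theorem~\ref{main}\eqref{every} and \eqref{most}}

By \eqref{Lbound}, we can choose a constant $u \geq 2$ so large that $(1 - 1/u)^{-DL} \ll N^{\eps/2}$ for each $\OO$ in \eqref{reduce}. For this fixed $u$, we have $u^{20s} \ll N^{\eps/2}$. Part \eqref{every} follows from \eqref{key} and \eqref{reduce}, with $C = \log_2 u$.

For $N \leq X$, we have $2 + DL \ll \log X$. Part \eqref{most} follows from \eqref{key2}, \eqref{typical}, and \eqref{reduce}. \qed

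\subsection{Proof of Theorem~\ref{main}\eqref{total}}

Suppose that
\begin{equation}\label{gamma}
R_{k,D}(N) \ll N^\gamma H(N)^C
\end{equation}
with $0 < \gamma < 1$ and $C \geq 1$. Put $\beta = (1 - \gamma)/C$. By Proposition~\ref{averages}\eqref{avall}, the levels $N \leq X$ with $H(N) \leq X^\beta$ contribute
\[
\ll X^{\gamma + \beta(C-1)} \sum_{N \leq X} H(N) \ll X^{2-\beta}(\log X)^3 .
\]
By the same proposition, there are $O(X^{1-\beta}(\log X)^3)$ other levels. Each of them has $O(X\log X)$ newforms. The whole sum is thus $O(X^{2-\beta}(\log X)^4)$, so any $\delta < \beta$ is admissible. Part \eqref{every} gives \eqref{gamma} with $\gamma = 1/2$, which proves the first assertion.

Now let $D = 1$ and $k \geq 4$. Apply \eqref{key} with $\OO = \ZZ_2$, $\kappa = 1$, and $u = 4k$. We have
\[
\frac{k}{2}\log_2\frac{4k}{4k-1} \leq \frac{k}{(8k-2)\log 2} \leq \frac{4}{30\log 2} < 0.193 .
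\]
By \eqref{Lbound}, the bound \eqref{gamma} holds with $\gamma = 0.195$ and $C = \log_2(4k)$. Then $\beta > 4/(5\log_2(4k))$, as required. This completes the proof of Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{twoadic}}

Let $\cF$ be the set of all $\OO$-valued newforms of level $N$. We may assume that $M = M(N) \geq 1$. There are $O(N\log 2N)$ newforms in all, so $2 + \kappa L \leq Q/M$ for some $Q \ll N(\log 2N)^2$. Then \eqref{key2} gives $M \leq (Q/M)^{\lambda(N)}$, that is,
\[
M \leq Q^{1 - 1/(\lambda(N)+1)} .
\]
By Proposition~\ref{averages}\eqref{avprime}, $\lambda(N)$ is bounded for primes $N$ outside a set of upper density at most $\eps$. This proves part \eqref{twoprime}. Part \eqref{twomost} follows in the same way from \eqref{typical}. \qed

\section{Arbitrary Hecke fields}\label{sec:general}

We used the residue field $\FF_2$ in section~\ref{sec:special} only to count residual representations and their cocycles. For other residue fields, the same counts follow from the discriminant multiplicity conjecture; see \cite{duke, ptw}.

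\begin{conj}\label{mult}
For all $n \geq 2$ and $\eps > 0$, the number of fields of degree $n$ and discriminant $\Delta$ is $O_{n,\eps}(|\Delta|^\eps)$.
\end{conj}

\begin{theorem}\label{conditional}
Assume Conjecture~\ref{mult}.
\begin{enumerate}
\item For all $D$ and $\eps > 0$, the number of newforms of level $N$ with Hecke field of degree at most $D$ is $O(N^\eps)$.
\item For all $\ell$ and $\OO$, the proportion of newforms of level $N$ that are $\OO$-valued tends to $0$ as $N \to \infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\ell$ and $\OO$, and let $\Gamma = \GL_2(\FF[t]/(t^2))$. A field of degree at most $\#\Gamma$ that is unramified outside $\ell N\infty$ has discriminant dividing $\prod_{p \mid \ell N} p^b$, where $b$ depends only on $\Gamma$. This leaves $O(N^\eps)$ possible discriminants. Conjecture~\ref{mult} therefore gives $\#\Hom(G, \Gamma) \ll N^\eps$ for every $\eps > 0$.

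A homomorphism $G \to \Gamma$ is the same as a pair consisting of a homomorphism $\rbar \colon G \to \GL_2(\FF)$ and an element of $Z^1(G, \ad\rbar)$. So for fixed $C \geq 1$ and $u = (\#\FF)^C$,
\[
\sum_{\rbar} u^{d(\rbar)} \leq \big(\#\Hom(G, \Gamma)\big)^C \ll_C N^\eps .
\]
Taking $C$ large in Theorem~\ref{det} and using \eqref{Lbound}, we find that
\begin{equation}\label{boundedkappa}
\#\cF \ll_{\kappa_0} N^\eps \qquad \text{whenever } \kappa \leq \kappa_0 .
\end{equation}

For the first assertion, let $\OO$ be the ring of integers in the compositum of all extensions of $\QQ_2$ of degree at most $D$. All the newforms in question are $\OO$-valued, and they form a Galois-stable set. So \eqref{boundedkappa} applies with $\kappa_0 = 1$.

For the second assertion, suppose that a proportion at least $c > 0$ of the newforms of level $N$ are $\OO$-valued. Then $\kappa \leq 1/c$, so \eqref{boundedkappa} shows that there are $O_c(N^{1/2})$ of them. There are also $\gg_c N/\log\log N$ of them when $N$ is large, by \cite{martin}. Hence $N$ is bounded in terms of $c$.
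\end{proof}

\section{Comparison with expectations}

In weight $2$, Kedlaya and Medvedovsky \cite{km} expect only $O(X^{5/6})$ levels up to $X$ to carry a rational newform. For $k > 4$, the evidence of Roberts \cite{roberts} points to finitely many rational newforms without complex multiplication, up to twist. Our bounds are weaker than these predictions. They do remove almost all of the gap for a typical level: the exponent of $N$ falls from $1$ to $0$.

For tabulation, note that the definition of a $y$-good prime does not involve $k$. Given $\eps$, one value of $y$ therefore works in all weights at once, for all primes $N$ outside a set of upper density $\eps$. At such a level, a rational newform of given weight is determined by its semisimplified mod-2 representation and its coefficients $a_p$ with $p \leq y$.

\end{document}
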